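# Stable Islands and Non-Ergodic Waves in Robnik Billiards near the Cardioid

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Robnik billiards $z+\lambda z^2$ are commonly treated as fully chaotic for $\lambda>0.279$, although numerical continuation of periodic orbits has revealed narrow windows of stability beyond that value. We prove that such windows are dense in a whole interval $(\lambda_*,1/2)$ ending at the ergodic cardioid. The fully chaotic parameters are therefore nowhere dense in this interval, and a residual set of its parameters has infinitely many stable periodic orbits. For almost every $\lambda$ in an open and dense subset of the interval, a positive proportion of the Dirichlet eigenfunctions fail to equidistribute.

## 1 Introduction

The spectrum of a plane billiard is expected to reflect how its classical phase space divides into regular and chaotic parts. In the model of Berry and Robnik [1] this division enters through one number, the chaotic fraction $q$. The standard test family, introduced by Robnik [2], consists of the images $\Omega_\lambda$ of the unit disc under $z\mapsto z+\lambda z^2+\lambda$, with boundary

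$$\gamma_\lambda(t)=(1+2\lambda\cos t)\,e^{it},\qquad 0\le\lambda\le 1/2 .$$

The translation by $\lambda$ puts the cusp of the cardioid ($\lambda=1/2$) at the origin. Rehfeld et al. [3] measured three of these billiards as superconducting cavities and found agreement between the spectral and classical values of $q$. Their classical input was that regular motion is absent above $\lambda=0.279$.

For $\lambda<1/4$, Lazutkin's caustics [4] give $q<1$. The cardioid is hyperbolic and ergodic [5,6,7]. Hayli et al. [8] proved that a stable orbit survives slightly beyond $\lambda=1/4$, and $0.279$ is the extrapolated end of its period-doubling cascade. The closest earlier work is by Dullin and Bäcker [9]. They continued periodic and cusp orbits numerically, found evidence for a sequence of saddle-node bifurcations tending to $\lambda=1/2$, and pointed to the Newhouse phenomenon. I know of no proof that even one sequence of non-ergodic parameters tends to $1/2$. Rigorous results exist for the standard map [10], for softened dispersing billiards [11], and for tables with modified circular pieces [12].

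We prove that stable islands occur for an open and dense set of all parameters near $1/2$ (Theorem 1). We then show that they affect a positive proportion of the exact wave modes (Theorem 2).

The idea is as follows. For $\lambda<1/2$ the cusp opens into a concave tip with an inflection point on each side. We join two long unstable orbits at a reflection near an inflection point and use the tip to close them up. With $\delta=1-2\lambda$, the normal at the inflection point turns at a rate of order $\delta^{-1/2}$, while the directions of the two orbits move at a bounded rate. This forces a saddle-node bifurcation. Such bifurcations are dense because the available directions form a thick set.

The use of thick sets follows Newhouse [13] and Duarte [10], here in a form close to Schmidt's games [14]. The invariant cone is Wojtkowski's [5], and the continuation of cusp orbits appears in [9]. The use of eigenvalue variation in Theorem 2 follows Hassell [15] and Gomes [16].

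## 2 Construction

Let $\psi$ be the direction of the positively oriented tangent and $R$ the radius of curvature. A *state* is a pair $(\psi,\theta)$, where $\theta\in(0,\pi)$ is the angle from the tangent to the outgoing ray. The ray has direction $\alpha=\psi+\theta$. Away from the cusp we use $(\psi,\theta)$ to identify states of $\Omega_\lambda$ with states of the cardioid.

Along an orbit, chord $j$ joins states $j$ and $j+1$ and has length $\tau_j$. Put

$$d_j=R_j\sin\theta_j,\qquad e_j=\tau_j-d_j-d_{j+1}.$$

For a one-parameter family of orbits write $\omega_j=\alpha_j'$. Differentiating the condition that a chord joins its end points gives $\tau_j\omega_j=d_j\psi_j'+d_{j+1}\psi_{j+1}'$. The law of reflection gives $2\psi_j'=\omega_j+\omega_{j-1}$ and $2\theta_j'=\omega_j-\omega_{j-1}$. Hence

$$d_{j+1}(\omega_{j+1}-\omega_j)=d_j(\omega_j-\omega_{j-1})+2e_j\omega_j. \tag{1}$$

A *front* is a smooth curve of states with $0<\theta'<\psi'$. As long as $d_j,e_j>0$, fronts are mapped to fronts, with expansion

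$$\Lambda_j=\frac{\omega_{j+1}}{\omega_j}=1+\frac{p_j+2e_j}{d_{j+1}},\qquad p_j=d_j\,\frac{\omega_j-\omega_{j-1}}{\omega_j}>0. \tag{2}$$

By (1), both $\omega_n/\omega_0$ and $p_n\omega_n/\omega_0$ are polynomials in $p_0,e_j,1/d_{j+1}$ ($j<n$) with positive coefficients and degree at most one in each variable. Their logarithmic partial derivatives therefore lie in $[0,1]$. Writing Var for total variation, we obtain

$$\operatorname{Var}\log\frac{\omega_n}{\omega_0},\ \ \operatorname{Var}\log p_n\ \le\ \operatorname{Var}\log p_0+\sum_{j<n}\bigl(\operatorname{Var}\log e_j+\operatorname{Var}\log d_{j+1}\bigr). \tag{3}$$

For the cardioid, $t\in(-\pi,\pi)$, $\psi=\pi/2+3t/2$ and $R=\frac43\cos(t/2)$. A state is *regular* if its chord does not meet the cusp. Put $h_j=(t_{j+1}-t_j)/2$, so that regular chords have $0<|h_j|<\pi/2$. Call a chord *long* if $|h|\ge\pi/8$ and *short* if $|h|\le\pi/7$; the overlap is deliberate. Finally put $\sigma=\pi-|t|$ and

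$$\mu=(\pi+t)\sin\theta\quad(\theta<\pi/2),\qquad \mu=(\pi-t)\sin\theta\quad(\theta>\pi/2),$$

with $\mu=\sigma$ at $\theta=\pi/2$. Thus $\sigma\sin\theta\le\mu\le2\pi\sin\theta$. The letters $c,C$ denote positive constants that never depend on $\lambda$ or on the number of reflections in this section.

**Lemma 1.** *In the cardioid the following hold.*

*(a) We have $e_j>0$ and $\sin\theta_j,\sin\theta_{j+1}\le3|h_j|$. On a front, $\Lambda_j\ge c|h_j|/\sigma_{j+1}$, $\ h_j'=(\omega_{j+1}-\omega_{j-1})/6$, and*

$$|(\log e_j)'|+|(\log d_{j+1})'|\le CN_j,\qquad N_j:=\frac{h_j'}{|h_j|}+\frac{\theta_{j+1}'}{\sin\theta_{j+1}}+\frac{t_{j+1}'}{\sigma_{j+1}}.$$

*On long chords $e_j\ge c$ and $\Lambda_j\ge1+c$.*

*(b) Along a short chord $\mu$ strictly increases. Consecutive short chords have the same sign of $h$.*

*(c) A front contains at most one ray aimed at the cusp. The signed distance from the cusp to the ray changes sign there. From at least one side $\Lambda_0\to\infty$, and on a side where $\Lambda_0$ stays bounded, $|h_0|\to\pi/2$.*

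*(d) Every front has an interior ray whose orbit meets the cusp. This fact and the sign change in (c) also hold for Lipschitz curves parametrized by $\alpha$ with $0\le\theta'\le\psi'$.*

*Proof.* (a) By symmetry take $h=h_0>0$, and put $m=(t_0+t_1)/2$. The chord is the vector $2i\sin h\,e^{im}(1+\cos h\,e^{im})$. Write $1+\cos h\,e^{im}=De^{i(m/2-\chi)}$, where

$$D\cos\chi=(1+\cos h)\cos\tfrac m2,\qquad D\sin\chi=(1-\cos h)\sin\tfrac m2 .$$

Then $\tau=2D\sin h$, $\ \theta_0=3h/2-\chi$ and $\theta_1=3h/2+\chi$. Substitution gives

$$d_{0,1}=\frac{2\sin h}{3D}\bigl(1+3\cos h\cos m+2\cos^2h\pm\sin h\sin m\bigr),\qquad e_0=\frac{2\sin^3h}{3D}. \tag{4}$$

We have $D\ge\cos(m/2)\ge\sigma_1/2\pi$. Since $D=|1+(e^{it_0}+e^{it_1})/2|$, also $D\le\sigma_1+h$, and $|D'|\le t_1'$ on a front. Moreover $d_1\le2\sigma_1h$, so

$$\Lambda_0\ge1+\frac{ch^2}{\sigma_1(\sigma_1+h)}\ge \frac{c'h}{\sigma_1}.$$

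The other claims follow from (4) and $t_j'=(\omega_j+\omega_{j-1})/3$.

(b) Here $\theta_0+\theta_1=3h<\pi/2$, which gives the statement about signs. If $m\ge0$, then $\theta_1\ge\theta_0$ and $t_1>t_0$. If $m<0$, then $d_1>d_0$ by (4), and $(\pi+t)/\cos(t/2)$ is increasing. In both cases $\mu_1>\mu_0$.

(c) Let $\zeta=\langle-\gamma,ie^{i\alpha}\rangle$ be the signed distance. The cardioid is star-shaped about the cusp, so $\zeta=0$ only for rays aimed at it. For such a ray $d_0=\frac23|\gamma|$, and

$$\zeta'=d_0\psi'-|\gamma|\omega_0\le-|\gamma|\omega_0/3<0 .$$

So $\zeta$ has at most one zero, and it changes sign there. From each side, the next reflection point tends either to the cusp or to the point opposite $\gamma(t_0)$, in which case $|h_0|\to\pi/2$. On at least one side the lines cross the negative real axis, which lies outside the table, so the limit is the cusp. Whenever the limit is the cusp, $d_1\to0$ and $e_0\to|\gamma|/3$, hence $\Lambda_0\to\infty$.

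(d) By (b), in a run of short chords $t$ moves monotonically with steps bounded below. Every infinite regular orbit therefore has infinitely many long chords, and $\omega_n\uparrow\infty$ along it. If no interior ray met the cusp, we would have $\int\omega_{n-1}\le\int\psi_n'\le3\pi$ for all $n$, contradicting monotone convergence. For Lipschitz curves the same relations hold almost everywhere. ∎

The next lemma is the main estimate. It says that most of a small front can be magnified by a large factor, with little distortion, while staying a fixed distance from the cusp. For small $\rho>0$ put

$$B=\rho^{-1/20},\qquad \eta=\rho^{7/10},\qquad L=\log(1/\rho),\qquad S=\{\sigma>\rho^2,\ \mu>\eta\}.$$

The set $S$ is open and relatively compact in the space of cardioid states.

**Lemma 2.** *For every sufficiently small $\rho$ there is a compact set $Q_1$ of regular cardioid states such that the following holds in $\Omega_\lambda$ for all $\lambda$ close enough to $1/2$. Let a front in $S$ be parametrized by $\alpha_0\in I$, with $2\rho\le|I|\le3B\rho$ and $\operatorname{Var}\log p_0\le1/2$. Put $r=|I|/B$. Then for all $x\in I$ outside a set of measure $|I|/100$ there is $n\ge1$ such that, on $[x-r,x+r]\subset I$:*

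- *states $0,\dots,n-1$ lie in $Q_1$, and state $n$ lies in $S$;*
- *$\omega_n\ge B$;*
- *$\sum_{j<n}(\operatorname{Var}\log e_j+\operatorname{Var}\log d_{j+1})\le1/20$.*

*Proof.* We first treat the cardioid, assuming only $\operatorname{Var}\log p_0\le1$. Constants are independent of $\rho$, and $o(1)$ refers to $\rho\to0$.

Let $S'$ consist of the states with $\sigma\ge2\rho^2$ that either satisfy $\sigma\sin\theta\ge2\eta$ or end a short chord starting in $S$. By Lemma 1(b), the closure of $S'$ is a compact subset of $S$.

*Subdivision.* We construct intervals $I=I_0\supset I_1\supset\cdots$ such that on $I_j$ the first $j$ chords are regular, $\omega_j\le6B$, and states $1,\dots,j$ lie in $S'$ with $\sigma\ge c\eta/B$.

By Lemma 1(c), removing at most one *cut point* from $I_j$ leaves one or two intervals on which chord $j$ is regular. Call such an interval $J$ *fast* if $\Lambda_j\ge2B$ throughout, and *slow* otherwise. A fast interval is declared *terminal*, with $n=j+1$.

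Let $J$ be slow, with $\Lambda_j(x_*)<2B$. Let $J_*\subset J$ be the maximal interval around $x_*$ on which $\Lambda_j\le20B$. On $J_*$ we have $\omega_{j+1}\le120B^2$. Since state $j$ is in $S$, we have $|h_j|\ge c\eta$, and so $\sigma_{j+1}\ge c\eta/B$ by Lemma 1(a). If chord $j$ is long, (2) gives $d_{j+1}\ge c/B$. In either case state $j+1$ lies in $S'$.

At a point of $J_*$, at most $CL$ of the chords $0,\dots,j$ are long, since each long chord expands by $1+c$. Between long chords $t$ is monotone with steps at least $c\eta$. Therefore

$$j+1\le \frac{CL}\eta,\qquad \sum_{i\le j}\frac1{\sigma_{i+1}}\le CL\Bigl(\frac B\eta+\frac L\eta\Bigr)\le\frac{CLB}\eta .$$

The sums of $h_i'$ and of $\theta_{i+1}'$ telescope and are at most $\omega_{j+1}$. Their denominators in $N_i$ are at least $c\eta$. It follows that

$$\sum_{i\le j}\int_{J_*}N_i\le CB^2\cdot\frac{LB}{\eta}\cdot|I|\le CL\rho^{1/10}=o(1). \tag{5}$$

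By (2) and (3), the variations of $\log\Lambda_j$ and $\log\omega_{j+1}$ on $J_*$ are at most $1+o(1)$. Thus $\Lambda_j\le6B$ on $J_*$, which forces $J_*=J$. If $\omega_{j+1}\ge2B$ throughout $J$, declare $J$ terminal with $n=j+1$. Otherwise $\omega_{j+1}\le6B$ on $J$, and we set $I_{j+1}=J$.

At a cut, Lemma 1(c) shows that at most one side is slow, so $I_{j+1}$ is well defined. On that side $|h_j|\to\pi/2$, and by (5) chord $j$ is long on the whole side. Hence there are at most $CL$ cuts and at most $CL$ terminal intervals. The terminal intervals cover $I$ apart from the cuts, and $n\le CL/\eta$ on each.

*Exclusion.* From a slow terminal interval discard the points within $2r$ of its ends.

On a fast interval $J$ we have $t_n'\ge2/3$ and $\theta_n'\ge1$. So the subinterval $J'=\{\sigma_n\ge2\rho^2,\ \sin\theta_n\ge\rho^2\}$ satisfies $|J\setminus J'|\le C\rho^2$. Since $h_{n-1},\theta_n,t_n$ are monotone, $\int_{J'}N_{n-1}\le CL$. Discard $x\in J$ in three cases.

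1. $[x-2r,x+2r]\not\subset J'$. This removes measure at most $4r+C\rho^2$.
2. $\int_{x-r}^{x+r}N_{n-1}>1/L$. By Markov's inequality this removes a further measure at most $CL^2r$.
3. Chord $n-1$ is long at $x$ and $\sigma_n\sin\theta_n<3\eta$. At such points (2) gives $t_n',\theta_n'\ge c/\eta$, and one of $\sigma_n,\sin\theta_n$ is below $\sqrt{3\eta}$. By monotonicity this removes measure at most $C\eta^{3/2}$.

Since $\eta^{3/2}=\rho^{21/20}$, the total measure removed is at most

$$CL\,(L^2|I|/B+\rho^2+\eta^{3/2})=o(|I|).$$

For every remaining $x$, on $[x-r,x+r]$ we have $\omega_n\ge2B$ and $\sum_{i<n}\int N_i=o(1)$. State $n$ lies in $S'$ there. Indeed, on a fast interval either the last chord is short throughout $[x-r,x+r]$, or $\sigma_n\sin\theta_n\ge2\eta$ throughout.

All chords involved have $|h_i|\ge c\eta$ and end points with $\sigma\ge\rho^2$. They also satisfy $\pi/2-|h_i|\ge cr$, because $h_i'\ge c$ on long chords and we are at distance at least $r$ from the ends of the terminal interval. So their initial states lie in a compact set of regular states depending only on $\rho$. Let $Q_1$ be a compact neighbourhood of it consisting of regular states.

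*Perturbation.* Now fix $\rho$. As $\lambda\to1/2$, the billiard map and the function $e$ converge in $C^1$ near $Q_1$, and $d$ converges in $C^1$ on compact sets of states. A front as in the statement is thus a cardioid front with $\operatorname{Var}\log p_0\le1$. The conclusions just proved involve a bounded number of iterates and hold with uniform margins. They therefore persist for $\lambda$ close to $1/2$. ∎

From now on $\rho$ is fixed, with $B\ge100$, and $\lambda<1/2$ is close to $1/2$. Constants may depend on $\rho$.

Consider the rays leaving the origin in direction $\alpha_0=x$. In the cardioid their first state is $t_1=x$, $\theta_1=(\pi+x)/2$, which is a front with $\omega_1=2$. Put $r_k=\rho B^{-k}$ and $U_k(x)=[x-r_k,x+r_k]$. Let $\mathcal G_k$ be the set of $x$ for which there is $n\ge1$ such that, on $U_k(x)$, state $1$ forms a front, states $1,\dots,n-1$ lie in $Q_1$, state $n$ lies in $S$, $\ \omega_nr_k\ge\rho$, and

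$$\operatorname{Var}\log\omega_1+\operatorname{Var}\log p_1+\sum_{j=1}^{n-1}\bigl(\operatorname{Var}\log e_j+\operatorname{Var}\log d_{j+1}\bigr)\le\tfrac1{10}. \tag{6}$$

**Lemma 3.** *We have $[1,2]\subset\mathcal G_0$. If $x\in\mathcal G_k$, then $\mathcal G_{k+1}$ contains at least $9/10$ of the measure of $U_k(x)$.*

*Proof.* For the first claim take $n=1$. For the second, let $n$ belong to $x$ and put $w=\min_{U_k(x)}\omega_n$. By (3), $\omega_n\le e^{1/10}w$ on $U_k(x)$.

If $wr_{k+1}\ge\rho$, every $y$ with $U_{k+1}(y)\subset U_k(x)$ lies in $\mathcal G_{k+1}$, with the same $n$.

Otherwise the front at time $n$ has $2\rho\le|I|\le3B\rho$, and Lemma 2 applies. The interval $U_{k+1}(y)$ is mapped to within $e^{1/10}wr_{k+1}\le|I|/B$ of the image of $y$. Discard the $y$ whose image is exceptional in Lemma 2, a fraction at most $e^{1/10}/100$. Discard also those for which the left side of (6), taken over $U_{k+1}(y)$, exceeds $1/20$. By Markov's inequality this is a fraction at most $2/B$. The remaining $y$ lie in $\mathcal G_{k+1}$. ∎

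We now use the tip to close these orbits. At $t=\pi-u$ the inward normal has direction

$$\nu=-u+\arg(1-2\lambda e^{-iu}). \tag{7}$$

The boundary is concave for $|u|<u_*$, where $u_*\sim\sqrt{2\delta/3}$, and $|\nu|<\pi/2$ on this arc. For $u=\delta v$, formula (7) is analytic in $(\delta,v)$ up to $\delta=0$, where it equals $\arctan v$.

Let $V=\gamma_\lambda(0)$ be the vertex opposite the tip, and let $\phi$ range over a compact subset of $(-\pi,\pi)$. The implicit function theorem at $v=\tan(\phi/2)$ gives a point $Y_\lambda(\phi)$ of the tip at which a ray arriving from direction $\phi$ is reflected to $V$. This point is analytic in $(\lambda,\phi)$ up to $\lambda=1/2$, and $Y_{1/2}\equiv0$.

Both segments lie in the table for small $\delta$. The concave arc lies behind the tangent at $Y_\lambda$. For $u_*\le|u|\le u_0$, the boundary is seen from $Y_\lambda$ in directions $\pi+O(u_0)$, which for small $u_0$ avoid both segments. The rest of the boundary converges to the cardioid.

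For a compact set $Q_2$ of regular cardioid states and $\phi_0<\pi$, define an *arm* to be an orbit from the origin with directions $\alpha_0\in[\frac12,\frac52],\alpha_1,\dots,\alpha_n$, where $n\ge1$, such that

- states $1,\dots,n-1$ lie in $Q_2$;
- chord $n$ ends at $Y_\lambda(\phi)$, where $\phi\equiv\alpha_n-\pi$ and $|\phi|\le\phi_0$.

An arm then continues to $V$. It is determined by its initial direction.

**Lemma 4.** *One can choose $Q_2$ and $\phi_0$ so that, for all $\lambda$ close to $1/2$, all $k$ and all $x\in\mathcal G_k\cap[1,2]$, some arm has initial direction in $U_k(x)$ and at least $ck$ reflections.*

*Proof.* At the time $n$ belonging to $x$ we have $\omega_n\ge B^k$, so $n\ge ck$. The image of $U_k(x)$ contains a front in $S$ of $\alpha$-length $2\rho$.

The Lipschitz curves of that length in $\overline S$ with $0\le\theta'\le\psi'$ form a $C^0$-compact family. By Lemma 1(d), each contains a subarc that, after finitely many regular reflections in the cardioid, sweeps across the cusp with a sign change of $\zeta$. For nearby curves and nearby $\lambda$, the signed distance from $Y_\lambda(\alpha-\pi)$ to the ray also changes sign, and so it vanishes somewhere. A finite cover of the family gives $Q_2\supset Q_1$ and $\phi_0$. ∎

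**Lemma 5.** *There is $\varepsilon_1>0$ such that every arm at a parameter close to $1/2$ continues analytically to all starting points $|z|<\varepsilon_1$ and all $\lambda\in(1/2-\varepsilon_1,1/2]$. Its initial direction $A(z,\lambda)$ has derivatives of each order bounded uniformly over all arms. Any two arms satisfy*

$$|\nabla_z(A-\tilde A)|\le C|A-\tilde A|. \tag{8}$$

*Proof.* Take $\alpha_0,\dots,\alpha_n$ as unknowns. Let $\Gamma_j$ be the boundary point with tangent direction $(\alpha_{j-1}+\alpha_j)/2$, on the branch fixed by the given arm. Put $\Gamma_0=z$ and $\Gamma_{n+1}=Y_\lambda(\alpha_n-\pi)$. The orbit equations are

$$\langle\Gamma_{j+1}-\Gamma_j,\ ie^{i\alpha_j}\rangle=0,\qquad 0\le j\le n. \tag{9}$$

Up to the factor $-1/2$, their linearization is

$$-d_{j+1}\omega_{j+1}+(d_j+d_{j+1}+2e_j)\omega_j-d_j\omega_{j-1}.$$

Here $d_0=d_{n+1}=0$. For $j=0,n$ we have $e_j=\tau_j/3+o(1)$ as $z\to0$ and $\lambda\to1/2$; the motion of $Y_\lambda$ is absorbed in the $o(1)$. Thus all $e_j\ge c$.

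The matrix is diagonally dominant, so its inverse is bounded in the maximum norm independently of $n$. Each equation involves at most three unknowns and has uniformly bounded derivatives. The implicit function theorem therefore gives the continuation and the bounds, uniformly in $n$.

Under a variation of $z$, the linearized equations with $j\ge1$ are homogeneous. Backward induction from $j=n$ gives $(d_j+2e_j)|\omega_j|\le d_j|\omega_{j-1}|$. Hence $|\nabla_z\alpha_j|\le C\beta^j$ for a fixed $\beta<1$.

Now put $\Delta_j=\alpha_j-\tilde\alpha_j$ and fix a small $\varepsilon_2>0$. As long as $|\Delta_0|,\dots,|\Delta_j|<\varepsilon_2$, the $j$-th chords are close, so either both are final or neither is. If both are final, diagonal dominance shows that the arms coincide. If neither is, then $\Delta_{j+1}=O(\varepsilon_2)$, and subtracting the equations (9) gives

$$\Delta_{j+1}-\Delta_j=a_j(\Delta_j-\Delta_{j-1})+b_j\Delta_j .$$

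Here $a_0=0$. The other coefficients are bounded above and below by positive constants and have $z$-gradients $O(\beta^j)$.

For distinct arms there is thus a first index $l$ with $|\Delta_l|\ge\varepsilon_2$. As in (3), $\Delta_l/\Delta_0$ is a polynomial with positive coefficients and degree at most one in each $a_j,b_j$. Therefore

$$\bigl|\nabla_z\log|\Delta_0|\bigr|\le C/\varepsilon_2+C\textstyle\sum_j\beta^j\le C.\qquad∎$$

## 3 Results and Discussion

Call a periodic orbit a *twist orbit* if its reflections are transversal, it is elliptic without resonances of order $\le4$, and its first Birkhoff coefficient is non-zero. By KAM theory [17], such an orbit is stable and is surrounded by invariant circles of positive total measure that carry quasiperiodic motion. Twist orbits persist under small changes of $\lambda$.

**Theorem 1.** *There is $\lambda_*<1/2$ such that, for every $N$, the billiard $\Omega_\lambda$ has a twist orbit of minimal period greater than $N$ for an open and dense set of $\lambda\in(\lambda_*,1/2)$. In particular, the parameters in this interval for which the billiard is ergodic, or has a positive Lyapunov exponent almost everywhere, form a nowhere dense set. For a residual set of parameters there are infinitely many twist orbits.*

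*Proof.* Fix any $\lambda_0<1/2$ close enough to $1/2$. It suffices to find twist orbits of arbitrarily long period at parameters arbitrarily close to $\lambda_0$.

*Step 1: a saddle-node near $\lambda_0$.* Put $s=\sqrt\delta$, with value $s_0$ at $\lambda_0$. Consider the points $P=\gamma_\lambda(\pi-sv)$, $v\in[\frac12,2]$, around the upper inflection point. Then $P/s^2$ is analytic in $(s,v)$, and (7) gives

$$2\nu=\pi-s(3v+2/v)+O(s^3).$$

Near the cusp, the boundary higher than $P$ is a graph of small slope. Continued arms starting at $P$ are therefore true orbits.

Two arms $A_1,A_2$ join at $P$ by the law of reflection exactly when

$$G(s,v):=A_1(P,\lambda)+A_2(P,\lambda)-2\nu=0 .$$

By Lemma 5,

$$G=\text{const}+s(3v+2/v)+s^2H(s,v),$$

where $H$ is bounded in $C^2$ uniformly over all pairs of arms. For small $s$ we thus have $\partial_v^2G>0$ and $\partial_sG>4$. Moreover $G(s,\cdot)$ has an interior minimum $M(s)$ near $v=\sqrt{2/3}$, and $M'>4$.

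Let $\mathcal A$ be the set of initial directions of arms at $\lambda_0$. For the arms with directions $x,x'\in\mathcal A$, write

$$M(s_0)=x+x'-\pi+\Psi(x,x').$$

Then $|\Psi|\le Cs_0$. Integrating (8) gives

$$(A-\tilde A)(P)=(A-\tilde A)(0)\,\bigl(1+O(s_0^2)\bigr),$$

so $\Psi$ is Lipschitz on $\mathcal A\times\mathcal A$ with constant $Cs_0^2$. Extend $\Psi$ to $\mathbb R^2$ with the same two bounds. The equation $x+x'-\pi+\Psi=0$ then defines a homeomorphism $x'=g(x)$. Both $g$ and $g^{-1}$ are 2-Lipschitz, and $g(\pi/2)=\pi/2+O(s_0)$.

We choose $x_k$ with $x_k\in\mathcal G_k$ and $g(x_k)\in\mathcal G_k$, starting from $x_0=\pi/2$. The interval of length $r_k$ centred at $x_k$ is mapped by $g$ into $U_k(g(x_k))$. By Lemma 3, its points outside $\mathcal G_{k+1}$ have measure at most $0.2\,r_k$, and those outside $g^{-1}\mathcal G_{k+1}$ have measure at most $0.4\,r_k$. So $x_{k+1}$ can be chosen in it. All $x_k$ and $g(x_k)$ stay in $[1,2]$.

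Lemma 4 supplies arms within $r_k$ of $x_k$ and of $g(x_k)$. For this pair $|M(s_0)|\le3r_k$. For large $k$ there is therefore $s_1$ with $|s_1-s_0|\le r_k$ and $M(s_1)=0$. At $s_1$ the function $G$ has a non-degenerate double zero in $v$. For $s$ slightly below $s_1$ it has two simple zeros.

*Step 2: one of the new orbits is elliptic.* A zero of $G$ gives a path from $V$ backwards along the first arm to $P$, and along the second arm to $V$. Near $V$ use the area-preserving coordinates $(\xi,y)$, where $\xi$ is arc length from $V$ and $y=\cos\theta$. Let $\Phi$ be the iterate of the billiard map along this path.

Reflection in the symmetry axis combined with time reversal acts as $\mathcal R(\xi,y)=(-\xi,y)$. So the path followed by its reversed mirror image is a periodic orbit, with return map

$$\Pi=\mathcal R\Phi^{-1}\mathcal R\Phi .$$

The orbit visits $P$ only once, so it is primitive, and its period is at least $ck$. Writing $D\Phi=(\Phi_{ij})$, we find

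$$D\Pi=\begin{pmatrix}1+2\Phi_{12}\Phi_{21}&2\Phi_{12}\Phi_{22}\\ 2\Phi_{11}\Phi_{21}&1+2\Phi_{12}\Phi_{21}\end{pmatrix}. \tag{10}$$

Transport the line $\{\xi=0\}$ to $P$ from the two ends of the path. This gives the curves $\theta=\pi/2+\nu-A_1$ and $\theta=\pi/2-\nu+A_2$, whose difference is $G$. Hence at $s_1$ the first component of $\Phi(0,y)$ has a non-degenerate double zero. In particular $\Phi_{12}=0$ there, and $\Phi_{12}$ has opposite signs on the two new orbits.

We claim that $\Phi_{21}\ne0$ at $s_1$. Follow an infinitesimal beam from $V$ backwards along either arm. If it focuses at distance $f$ after one reflection, it focuses at distance

$$f^+=\Bigl(\frac2d-\frac1{\tau-f}\Bigr)^{-1}$$

after the next, where $d$ belongs to the new reflection. At $V$, the beam with $d\xi=0$ has $f=0$, and the beam with $dy=0$ has $f\approx4/3$. The distance to the tip is $\tau\approx2$.

At the tip $d<0$, so both beams get $f^+<0$. At each later reflection before $P$, the inequality $e>0$ gives $0<f^+<d$. In these ranges $f^+$ is strictly increasing in $f$. So the distance $F_i=\tau-f$ from the last focus to $P$ along arm $i$ is positive for both beams, and it is strictly smaller for the beam $dy=0$.

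The condition $\Phi_{12}=0$ says that the beams $d\xi=0$ satisfy the mirror equation $1/F_1+1/F_2=2/d(P)$. The condition $\Phi_{21}=0$ would say the same for the beams $dy=0$. Both cannot hold, which proves the claim.

By (10), one of the two new orbits has $\operatorname{tr}D\Pi=2\cos\epsilon$, with $\epsilon>0$ and $\epsilon\to0$ as $s\uparrow s_1$.

*Step 3: the twist.* We verify the non-degeneracy that Meyer [18] showed to be generic at such bifurcations. Centre $y$ at the fixed point. At $s_1$ the first component of $\Phi(0,y)$ is $b_0y^2+O(y^3)$ with $b_0\neq0$. Hence the first component of $\Pi(0,y)$ is $2b_0\Phi_{22}y^2+O(y^3)$, and $\Phi_{11}\Phi_{22}=1$.

At the elliptic point let $a=2\Phi_{11}\Phi_{21}$, and let $b$ be the coefficient of $y^2$ in the first component of $\Pi$. Both have non-zero limits as $s\uparrow s_1$. The substitution $\xi=-\epsilon^3X_1/(a^2b)$, $\ y=-\epsilon^2X_2/(ab)$ brings the 3-jet of $\Pi$ to the form

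$$X_1\mapsto X_1-\epsilon(X_2+X_2^2)+O(\epsilon^2),\qquad X_2\mapsto X_2+\epsilon X_1+O(\epsilon^2).$$

Take its logarithm in the Lie group of area-preserving 3-jets. This shows that it is the time-$\epsilon$ map of a quartic Hamiltonian

$$\tfrac12(X_1^2+X_2^2)+\tfrac13X_2^3+O(\epsilon).$$

The limiting oscillator has frequency $1-\frac56\mathcal I+O(\mathcal I^2)$ at action $\mathcal I$, and the coefficient of $\mathcal I$ depends continuously on the Hamiltonian. The first Birkhoff coefficient of the rescaled map is therefore $\epsilon(-\frac56+o(1))\ne0$. Small $\epsilon$ also excludes low resonances. We obtain a twist orbit for all $s$ in an interval $(s_2,s_1)$. The last assertion of the theorem follows by intersecting over $N$. ∎

We turn to the wave problem. Let $E_j(\lambda)$ be the Dirichlet eigenvalues of $\Omega_\lambda$ in increasing order, with orthonormal eigenfunctions $u_j$. The area is $|\Omega_\lambda|=\pi(1+2\lambda^2)$. As the proof below shows, eigenfunctions that equidistribute have level velocities $E_j'/E_j\to-4\lambda/(1+2\lambda^2)$, the value suggested by Weyl's law.

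We use one published result, Popov's quasimode construction [19]; see [20] for the orthogonality and the count, and [21] for the analytic setting. Suppose that an analytic table has a twist orbit without resonances of order $\le10$, and fix a neighbourhood of the orbit in phase space. Then there are $k_l\to\infty$ and functions $U_l$ obeying the Dirichlet condition such that

$$\|(\Delta+k_l^2)U_l\|=O(k_l^{-\infty}),\qquad \langle U_l,U_{l'}\rangle=\delta_{ll'}+O(\min(k_l,k_{l'})^{-\infty}),\qquad \#\{k_l\le k\}\sim ck^2 \tag{11}$$

with $c>0$, and the $U_l$ concentrate microlocally on invariant tori in that neighbourhood.

**Theorem 2.** *There is an open and dense set $\mathcal U\subset(\lambda_*,1/2)$ such that for almost every $\lambda\in\mathcal U$ there is $b>0$ with*

$$\liminf_{N\to\infty}\frac1N\,\#\Bigl\{j\le N:\ \Bigl|\frac{E_j'}{E_j}+\frac{4\lambda}{1+2\lambda^2}\Bigr|\ge b\Bigr\}>0 .$$

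*For any orthonormal eigenbasis, no subsequence of the corresponding $|u_j|^2$ equidistributes in $\Omega_\lambda$. In particular, $\Omega_\lambda$ is not quantum ergodic.*

*Proof.* Let $\mathcal U$ be the union of the windows $(s_2,s_1)$ found above, each shortened to exclude resonances of order $\le10$. We work on a compact subinterval of one window, and constants may now depend on it.

Pull the problem back to the unit disc, with weight $w=|1+2\lambda z|^2$, and put $\varphi=\partial_\lambda\log w$. The numbers $\kappa_j=1/E_j$ are the eigenvalues of $K=w^{1/2}(-\Delta)^{-1}w^{1/2}$, and $K'=(\varphi K+K\varphi)/2$. Outside a countable set of $\lambda$, the ordered eigenvalues and suitable eigenfunctions are locally analytic [22], and $K'$ compressed to each eigenspace is scalar.

Put $\varphi_{ij}=\langle\varphi u_i,u_j\rangle$. At these $\lambda$, and in every eigenbasis, $E_j'/E_j=-\varphi_{jj}$. Also $\varphi_{ij}=0$ when $i\ne j$ and $E_i=E_j$; such pairs are omitted from the sums below. The mean of $\varphi$ over $\Omega_\lambda$ is

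$$\bar\varphi=|\Omega_\lambda|'/|\Omega_\lambda|=4\lambda/(1+2\lambda^2).$$

*The island has a different mean.* Let $\ell(\lambda)$ be the length of the elliptic orbit. The orbit is a stationary broken geodesic of the metric $w|dz|^2$, so the mean of $\varphi$ along it is $2\ell'/\ell$.

Suppose that $2\ell'/\ell\equiv\bar\varphi$. Then $\ell^2/|\Omega_\lambda|$ is constant along the whole analytic curve $\{G=0\}$ through the saddle-node, and the two orbits born there have equal lengths. But the $v$-derivative of the total length of the two arms is a non-vanishing multiple of

$$\sin(A_1-\nu)+\sin(A_2-\nu)=2\sin\frac G2\,\cos\frac{A_1-A_2}2 ,$$

which has a fixed sign between the two zeros of $G$. So the lengths differ. Hence $2\ell'/\ell\ne\bar\varphi$ outside a discrete set of $\lambda$.

At such a $\lambda$, take the neighbourhood in (11) small. Semiclassical limits of the $U_l$ are invariant under the billiard flow, by propagation through transversal reflections [23]. Their means of $\varphi$ are therefore close to $2\ell'/\ell$. Thus for some $b>0$ and all large $l$,

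$$|\langle\varphi U_l,U_l\rangle-\bar\varphi|\ge3b. \tag{12}$$

*Close levels are weakly coupled.* We use the level repulsion of second-order perturbation theory, as in Pechukas' level dynamics [24]. The sum $Z_m=\kappa_1+\dots+\kappa_m$ is the maximum of $\operatorname{tr}(\mathcal PK)$ over orthogonal projections $\mathcal P$ of rank $m$. So $Z_m+Cm\lambda^2$ is convex, with derivative $O(m)$. Almost everywhere,

$$Z_m''\ge-Cm+2\sum_{i\le m<j}\frac{|K'_{ij}|^2}{\kappa_i-\kappa_j},\qquad K'_{ij}=\frac{\kappa_i+\kappa_j}2\,\varphi_{ij}.$$

Integrating with $m=i$ gives

$$\int\frac{|\varphi_{ij}|^2}{E_j-E_i}\,d\lambda\le Ci\qquad(i<j).$$

Multiply by $j^{-4}$ and sum over $i<j$. The sum is finite, so for almost every $\lambda$,

$$|\varphi_{ij}|^2\le C_\lambda\, j^4\,(E_j-E_i)\qquad\text{for all } i<j. \tag{13}$$

*Counting.* Fix $\lambda$ satisfying (12) and (13). There are at least $ck^2$ quasimodes with $k\le k_l\le2k$. Each lies, up to $O(k^{-\infty})$, in the span of the $u_j$ with $|E_j-k_l^2|\le k^{-14}$. By Weyl's law these indices are $O(k^2)$. By (13), the off-diagonal part of $(\varphi_{ij})$ on this span has entries $O(k^{-3})$ and hence norm $O(k^{-1})$. Therefore

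$$\langle\varphi U_l,U_l\rangle=\sum_{E_j\le5k^2}|\langle U_l,u_j\rangle|^2\varphi_{jj}+o(1).$$

Let $\mathcal X=\{j:E_j\le5k^2,\ |\varphi_{jj}-\bar\varphi|\ge b\}$. For large $k$, (12) gives

$$\sum_{j\in\mathcal X}|\langle U_l,u_j\rangle|^2\ge \frac b{2\|\varphi\|_\infty}.$$

Almost orthogonality gives $\sum_l|\langle U_l,u_j\rangle|^2\le2$ for each $j$. Summing over $l$, we obtain $\#\mathcal X\ge c'k^2$, and Weyl's law turns this into positive lower density. Since $\varphi$ is continuous on $\overline{\Omega}_\lambda$, these eigenfunctions cannot equidistribute. ∎

In summary, there is no threshold below $\lambda=1/2$ beyond which the Robnik billiards are fully chaotic. Near the cardioid, $q=1$ does not hold on any interval of parameters. For almost every parameter in the stable windows, a positive proportion of the exact modes differ from the chaotic prediction, and the difference shows in their level velocities.

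The proof gives no numerical value for $\lambda_*$ and no lower bound for $1-q$. It makes no claim about the particular cavity $\lambda=0.3$, and it is compatible with the value $q=0.99\pm0.03$ measured in [3]. Whether any single $\lambda<1/2$ gives an ergodic billiard remains open.
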